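\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\ol}{\overline}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Car}{\mathsf{C}}
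\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dlog}{dlog}
\numberwithin{equation}{section}

\begin{document}
\title{On algebraic cycles in abelian \'etale towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over a number field with a semismall morphism to an abelian variety $A$ of dimension at least $3$. Denote by $X_n$ the pullback of $X$ under multiplication by $n$. Assume that $A$ has absolutely simple reduction at a set of primes of positive density. We prove that, in every codimension and for all $n$, the algebraic classes on $X_n$ are spanned by pullbacks from a bounded level and by components of fibers. For suitable primes $p$, we also prove the $p$-adic Tate Conjecture for the part of the cohomology cut out by any character of large order prime to $p$. As a consequence, for a non-hyperelliptic curve of genus at least $4$ whose Jacobian satisfies our assumption, the Hodge, Tate and Mumford--Tate Conjectures hold for all powers of the new Prym varieties of all but finitely many cyclic \'etale covers.
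\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Statement of the main results.}\label{setup}
Let $k\subset\bC$ be a number field and $A/k$ an abelian variety of dimension $g$. Let $X/k$ be a smooth projective geometrically connected variety of dimension $d\ge1$, with a morphism $a\colon X\to A$. The varieties
\[
X_n=X\times_{A,[n]}A\qquad(n\ge1)
\]
form a tower of \'etale covers of $X$, with groups $A[n]$ over $\ol k$. Let $\chi$ be a $\ol\Q$-valued character of finite order of the Tate module $\varprojlim A[n](\ol k)$. We write $H^j(X,\chi)$ for the $\chi$-eigenspace in the Betti or $\ell$-adic cohomology of $X_n$, where $n$ is any multiple of the order of $\chi$.

The Betti and Hodge numbers in this tower are governed by the theorems of Green--Lazarsfeld and Simpson~\cite{GL91,Sim93}. We study the corresponding problem for the space $\Alg^j(X_n)\subset H^{2j}(X_n(\bC),\Q)$ spanned by algebraic cycles: do new cycles keep appearing as $n$ grows? For divisors on elliptic surfaces, this is the question about Mordell--Weil ranks in unramified abelian towers studied by Silverman~\cite{Sil04}. Hodge numbers do not answer it. For example, if $X$ is an ample divisor of even dimension in $A$, then every $\chi$ contributes to $H^{d/2,d/2}$.

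We answer the question in every codimension under the following hypotheses.
\begin{enumerate}
\item[(H1)] We have $g\ge3$, and $a$ is \emph{semismall}: $2\dim Y-\dim a(Y)\le d$ for every irreducible closed $Y\subset X$.
\item[(H2)] The primes of $k$ at which $A$ has good and absolutely simple reduction have positive lower natural density.
\end{enumerate}
Finite morphisms are semismall. Hypothesis (H2) holds if $\End(A_{\ol k})=\Z$ and $g$ is odd~\cite{Cha97}. It also holds if $A_{\ol k}$ is simple, has commutative endomorphism ring and satisfies the Mumford--Tate Conjecture~\cite{Zyw14}.

There is one obvious source of new cycles. By (H1), the geometric fibers of $a$ have only finitely many irreducible components of dimension $d/2$ in total. Let $\nu$ be their number. Each has $n^{2g}$ disjoint lifts to $X_n$, and we call the linear combinations of the classes of these lifts \emph{vertical}.

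Our main results say that there is no other source. They are the stabilization theorem for algebraic cycles (Theorem~\ref{A}), a case of the Tate Conjecture (Theorem~\ref{B}), and the Hodge, Tate and Mumford--Tate Conjectures for Prym varieties (Theorem~\ref{C}).

\subsection{Method of proof and outline of the paper.}
Only the middle degree $d=2i$ needs an argument. We reduce modulo a prime $p\nmid n$, where a character becomes a point of the dual abelian variety $\Ah$. A Tate class gives a de Rham class all of whose iterates under the divided Frobenius stay in the $i$-th step of the Hodge filtration. By the theorem of Deligne--Illusie, this condition makes sense at the generic point of $\Ah$.

In Section~\ref{sec:p}, we show that the generic space of solutions on which Frobenius is invertible has dimension at most $\nu$. The solutions form a coherent sheaf $P$ on $\Ah$ with a morphism $P\to V^*P$, where $V$ is the Verschiebung. The Fourier--Mukai transform and semismallness turn $P$ into a finite space of local cohomology classes along fibers of $a$. The Cartier operator permutes this space, which forces it to consist of cycle classes. The bound then holds outside a divisor whose degree is polynomial in $p$.

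In Section~\ref{sec:arith}, we show that this divisor cannot contain all Galois conjugates of a character whose order $n$ exceeds a fixed power of $p$. In Section~\ref{sec:proof} we choose $p\le(\log n)^2$ and obtain our first theorem.

\begin{maintheorem}[Theorem~\ref{thm:alg}]\label{A}
Assume \textup{(H1)} and \textup{(H2)}. There is an integer $N\ge1$ such that, for all $n$ and $j$, the space $\Alg^j(X_n)$ is spanned by the pullback of $\Alg^j(X_{\gcd(n,N)})$ and, if $2j=d$, the vertical classes.
\end{maintheorem}

The proof gives more than this. By a \emph{Tate class} we mean a class in $H^{2j}(X_{n,\ol k},\ol\Q_p(j))$ fixed by an open subgroup of $G_k$.

\begin{maintheorem}[Theorem~\ref{thm:tate}]\label{B}
Assume \textup{(H1)} and \textup{(H2)}. There are constants $p_0,c_0$ with the following property. Let $p\ge p_0$ lie below a prime of $k$ of degree one at which $A$ has absolutely simple reduction. If the order of $\chi$ is prime to $p$ and larger than $p^{c_0}$, then every $p$-adic Tate class in $H^*(X,\chi)$ is vertical, and in particular algebraic.
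\end{maintheorem}

Thus, for such $p$, the $p$-adic Tate Conjecture for a single variety in the tower implies it for all $X_n$ with $p\nmid n$.

\subsection{Examples}
Let $g\ge3$ be odd and $\End(A_{\ol k})=\Z$. If $X\subset A$ is any smooth ample divisor, then $\nu=0$. By the Lefschetz theorem, every connected finite \'etale cover of $X_{\ol k}$ is dominated by some $X_n$. Hence the rank of the group of cycles modulo homological equivalence is bounded over \emph{all} such covers.

Some simplicity hypothesis is necessary. Let $C$ be a curve of genus at least $2$ with Jacobian $J$, and take $C\times C\subset J\times J$. Then $\nu=0$, but the graphs of deck transformations give a nonzero algebraic class for every character $(\chi,\chi^{-1})$.

\subsection{Applications to Prym varieties}
Let $C/k$ be a smooth projective curve of genus $g$ with Jacobian $J$. For $\chi\ne1$, the space $H_\chi=H^1(C,\chi)$ has dimension $2g-2$. Let $\Xi$ be a finite set of nontrivial characters which is stable under the action of $\Gal(\ol\Q/\Q)$ on their values. There is an abelian variety $P_\Xi$ over $\ol k$, defined up to isogeny, with $H^1(P_\Xi)=\bigoplus_{\chi\in\Xi}H_\chi$. When $\Xi$ is a single orbit, $P_\Xi$ is the new Prym variety of a cyclic \'etale cover of $C$.

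\begin{maintheorem}[Theorems~\ref{thm:big} and~\ref{thm:hodge}]\label{C}
Let $C$ be non-hyperelliptic of genus $g\ge4$, and assume that $J$ satisfies \textup{(H2)}. There is an $n_0$ such that the following holds whenever all characters in $\Xi$ have order at least $n_0$.
\begin{enumerate}[(i)]
\item For every $\ell$ and every $\chi\in\Xi$, the $\ell$-adic algebraic monodromy group of $H_\chi$ contains $\SL_{2g-2}$.
\item The Hodge Conjecture, and for every $\ell$ the Tate and Mumford--Tate Conjectures, hold for all powers of $P_\Xi$.
\end{enumerate}
\end{maintheorem}

This applies to every non-hyperelliptic curve of odd genus $g\ge5$ over a number field with $\End(J_{\ol k})=\Z$.

\subsection{Relation to previous works.}
Ranks in towers of function fields were studied by Silverman~\cite{Sil04} and Ellenberg~\cite{Ell06}, among others. The recent preprint~\cite{MW26} shows, under a condition on the constant part, that the points of an abelian variety over the maximal unramified abelian extension of a complex function field are defined at a finite level. These results concern divisors. We know of no published result on the full tower in higher codimension.

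For curves or hypersurfaces moving in a family, Looijenga~\cite{Loo97} and Lawrence--Sawin~\cite{LS} prove that the twisted cohomology has large geometric monodromy. This controls a very general member of the family, but not a given member over $\ol\Q$ for infinitely many $\chi$ at once.

Several ideas in our proof come from elsewhere. Pink--Roessler~\cite{PR04} applied the Deligne--Illusie theorem to torsion line bundles in order to study jump loci. Maulik--Poonen~\cite{MP12} used the $p$-adic obstruction to lifting cycles in order to bound Picard numbers. Lemma~\ref{HP} is due to Hacon--Patakfalvi~\cite{HP16}, and Proposition~\ref{perverse} is a weak form of Baudin's equivalence between Cartier crystals and $V$-crystals~\cite{Bau}; we include proofs of both. The use of homotheties in Section~\ref{sec:arith} follows Lang~\cite{Lan65}. In Section~\ref{sec:prym} we use Larsen's alternative~\cite{Kat04} and the cycles of Schoen~\cite{Sch88}.

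\subsection{Future work}
We do not treat morphisms that fail to be semismall, or abelian varieties that fail (H2). In general we expect the characters that support cycles to be governed by finitely many torsion cosets. Outside Theorem~\ref{C}, our method does not reach Tate classes at an arbitrary prime, or Hodge classes that are not known to be absolute Hodge.

\subsection{Notation.}
We write $G_k=\Gal(\ol k/k)$ and fix embeddings $\ol\Q\subset\ol\Q_\ell$. The line bundle on $A$ attached to $x\in\Ah$ is $L_x$. Complexes of coherent sheaves are objects of the bounded derived category, and $\cH^j$ denotes a cohomology sheaf. All constants depend only on $k$ and $a\colon X\to A$ unless stated otherwise.

\section{Characteristic $p$ side}\label{sec:p}

We assume (H1) and (H2) until the end of Section~\ref{sec:proof}. In particular $A_{\ol k}$ is simple.

\subsection{Generic vanishing and reduction.}\label{reduction}

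\begin{lemma}\label{GV}
There is a finite closed subset $\Sigma\subset\Ah$ such that
\[
H^q(X,\Omega^j_X\otimes a^*L_x)=0\qquad\text{for }x\notin\Sigma\text{ and }j+q\ne d.
\]
For all but finitely many $\chi$, the cohomology $H^*(X,\chi)$ is concentrated in degree $d$.
\end{lemma}
\begin{proof}
Since $a$ is semismall, $Ra_*\bC[d]$ is perverse. Consider the characters of $\pi_1(A(\bC))$ for which the twist of this perverse sheaf has cohomology outside degree $0$. By~\cite{Sch15}, they lie in finitely many translates of character groups of quotients of $A$ of dimension less than $g$. As $A$ is simple, they are finite in number. Every $L_x$ comes from a unique unitary character, so the Hodge decomposition gives the first assertion.
\end{proof}

This proves Theorems~\ref{A} and~\ref{B} when $d$ is odd. From now on $d=2i$. Since $g\ge d$ and $g\ge3$, we have
\begin{equation}\label{g}
g\ge i+2.
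\end{equation}
On $\Ah\setminus\Sigma$, the spaces $H^{d-j}(X,\Omega_X^j\otimes a^*L_x)$ are the fibers of a vector bundle $E^j$. Let $r=\sum_j\rk E^j$. Fix a very ample divisor $\Theta$ on $\Ah$ such that each $E^j$ and each dual $(E^j)^\vee$ is a subsheaf of a direct sum of copies of $\cO(\Theta)$.

Let $v$ be a prime of $k$ with $k_v=\Q_p$, where $p$ is large. Then $X$, $A$ and $a$ have good reduction at $v$. The reduction of $a$ is semismall, with the same number $\nu$. The vanishing in Lemma~\ref{GV} and the stated properties of $\Theta$ persist after reduction. We also take $p>d+1$ and $p\nmid\Theta^g$.

\emph{For the rest of this section, $X$, $A$, $\Sigma$, $\Theta$ and $E^j$ denote the reductions over $\F_p$.} Let $F$ be the absolute Frobenius. On $A$ it is an isogeny, and we let $V\colon\Ah\to\Ah$ be the dual isogeny. We have $VF=[p]$ on $\Ah$, so $V^*\Theta$ is numerically equivalent to $p\Theta$. Let
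\[
\Phi\colon D^b_{\mathrm{coh}}(A)\xrightarrow{\ \sim\ }D^b_{\mathrm{coh}}(\Ah)
\]
be the Fourier--Mukai equivalence~\cite{Muk81}. It satisfies $\Phi\circ F_*=V^*\circ\Phi$.

\subsection{Frobenius chains.}
Since $X$ lifts to $\Z_p$ and $p>d$, Deligne--Illusie~\cite{DI87} construct an isomorphism
\[
\delta\colon\bigoplus_j\Omega^j_X[-j]\xrightarrow{\ \sim\ }F_*\Omega^\bullet_X
\]
in $D^b_{\mathrm{coh}}(X)$. It induces the inverse Cartier isomorphism on cohomology sheaves and commutes with \'etale pullback. Put
\[
\cE^j=Ra_*\Omega^j_X[d-j],\qquad \cZ=Ra_*F_*\Omega_X^{\ge i}[d].
\]
The components of $\delta^{-1}$, and the projection $\Omega^{\ge i}_X\to\Omega^i_X[-i]$, give morphisms
\[
\alpha_j\colon\cZ\to\cE^j,\qquad\beta\colon\cZ\to F_*\cE^i.
\]
We use the same letters for their images under $F_*$, $\Phi$ and $V^*$.

Away from $\Sigma\cup V^{-1}\Sigma$ we have $\Phi(\cE^j)=E^j$. There the transform of $Ra_*F_*\Omega_X^\bullet[d]$ is a vector bundle, filtered by subbundles with graded pieces $V^*E^j$. Hence $B=\Phi(\cZ)$ is a vector bundle there, with graded pieces $V^*E^j$ for $j\ge i$, and
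\begin{equation}\label{sub}
(\alpha_j)_j\colon B\to\bigoplus_jE^j\quad\text{is injective on every fiber.}
\end{equation}
Let $U\subset\Ah$ be the complement of the finite set $\bigcup_{t=0}^{2r+1}V^{-t}\Sigma$, and let $\eta$ be its generic point.

\begin{definition}
A \emph{chain of length $m$} at a field-valued point $x$ of $U$ is a sequence $z_0,\dots,z_m$ with $z_t\in(V^{t*}B)_x$ such that
\[
\alpha_j(z_t)=0\quad(j\ne i,\ 0\le t\le m),\qquad \alpha_i(z_{t+1})=\beta(z_t)\quad(0\le t<m).
\]
We let $\rho(x)$ be the dimension of the space of terms $z_r$ of chains of length $2r$ at $x$.
\end{definition}

By~\eqref{sub}, a chain is determined by $z_0$. Our aim is to prove $\rho(\eta)\le\nu$.

\begin{lemma}\label{P}
There are a coherent sheaf $P$ on $\Ah$ of rank $\rho(\eta)$, a generically bijective morphism $\theta\colon P\to V^*P$, and a morphism $z\colon P\to\Phi(F^r_*\cZ)$, such that $u=\alpha_i\circ z$ is generically injective and
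\begin{equation}\label{relation}
\beta\circ z=V^*(u)\circ\theta.
\end{equation}
\end{lemma}
\begin{proof}
Let $Q_m\subset B_\eta$ be the space of initial terms of chains of length $m$. Then
\[
Q_{m+1}=\{z\in Q_0:\beta(z)\in V^*\alpha_i(Q_m)\}.
\]
The $Q_m$ decrease, and they are constant as soon as two consecutive ones agree. Since $\dim Q_0\le r$, they are constant for $m\ge r$. Thus $z_0\mapsto z_1$ defines a linear map $\theta\colon Q_r\to V^*Q_r$.

Write $\theta^t\colon Q_r\to V^{t*}Q_r$ for the iterates. Since $\ker\theta^{t+1}=\theta^{-1}(V^*\ker\theta^t)$, these kernels are constant for $t\ge r$. Hence $P_\eta=\theta^r(Q_r)$ has dimension $\rho(\eta)$, and $V^{r*}\theta$ maps it isomorphically onto $V^*P_\eta$. We call this isomorphism $\theta$ again.

Let $P|_U$ be the saturated subsheaf of $V^{r*}B|_U$ with generic fiber $P_\eta$, and let $P$ be its reflexive extension to $\Ah$. As $V$ is flat, $V^*P$ is reflexive, and it is saturated in $V^{(r+1)*}B$ outside a finite set. For a local section $s$ of $P$, we have $\alpha_i(\theta s)=\beta(s)$ and $\alpha_j(\theta s)=0$ for $j\ne i$. By~\eqref{sub}, $\theta s$ is regular outside a finite set. So $\theta$ extends to a morphism $P\to V^*P$.

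The inclusion of $P$ gives $z$, with the required properties, outside a finite set $S\subset\Ah$. Let $\cK$ be $\Phi(F^r_*\cZ)$ or $\Phi(F^{r+1}_*\cE^i)$. It is the derived pushforward from $X\times\Ah$ of a complex of vector bundles in degrees $\ge-i$. So it is locally represented by free modules in degrees $\ge-i$. By~\eqref{g}, its local cohomology along $S$ lies in degrees $\ge g-i\ge2$. Therefore restriction to $\Ah\setminus S$ is bijective on $\Hom(P,\cK)$. Both $z$ and the identity~\eqref{relation} thus extend to $\Ah$.
\end{proof}

\subsection{Sheaves with a Verschiebung structure.}
Let $\bD=R\mathcal{H}om(-,\omega[g])$ be Grothendieck duality on $A$ or $\Ah$, and put $T=\Phi\circ\bD$. Since $\bD$ commutes with $F_*$, a morphism $F_*\cG\to\cG$ induces morphisms $\cH^l(T\cG)\to V^*\cH^l(T\cG)$. We call a morphism $Q\to V^*Q$ \emph{nilpotent} if some iterate $Q\to V^{e*}Q$ vanishes.

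\begin{lemma}[Hacon--Patakfalvi]\label{HP}
Let $\cG$ be a coherent sheaf on $A$ with a morphism $F_*\cG\to\cG$. Then $\cH^l(T\cG)$ is nilpotent for every $l<0$.
\end{lemma}
\begin{proof}
Let $M=\cO(t\Theta)$, with $t$ large and prime to $p$. Then $\cH^l(T\cG)\otimes M$ is globally generated, and its space of sections is $H^l(\Ah,T\cG\otimes M)$. So it suffices to show that $H^l(\Ah,T(F^e_*\cG)\otimes M)=0$ for large $e$.

Let $\widehat M$ be the Fourier--Mukai transform of $M$, a vector bundle on $A$. By the projection formula and Serre duality, the group in question is dual to $H^{-l}(A,\cG\otimes F^{e*}\widehat M^\vee)$. The isogeny $\phi\colon\Ah\to A$ defined by $M$ has degree prime to $p$, and $\phi^*\widehat M^\vee$ is a sum of copies of $M$~\cite[Proposition~3.11]{Muk81}. Hence our group is a direct summand of a sum of copies of $H^{-l}(\Ah,\phi^*\cG\otimes M^{p^e})$. This vanishes for large $e$ by Serre's theorem.
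\end{proof}

\begin{proposition}\label{perverse}
Let $P$ be a coherent sheaf on $\Ah$ with a generically bijective morphism $\theta\colon P\to V^*P$. Then there are a complex $\cN$ on $A$ and morphisms $\tau\colon\cN\to F_*\cN$ and $\iota\colon\Phi(\cN)\to P$ such that:
\begin{enumerate}[(i)]
\item $\cN$ lies in degrees $\le0$, and $\dim\supp\cH^{-l}(\cN)\le l$ for all $l\ge0$;
\item $\theta\circ\iota=V^*(\iota)\circ\Phi(\tau)$;
\item $\cH^0(\iota)$ is generically surjective.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $P=T(\cM)$. Then $\theta$ comes from a morphism $\kappa\colon F_*\cM\to\cM$. By~\cite[(3.8)]{Muk81}, $\cM$ is, up to pullback by $[-1]$, the Fourier--Mukai transform of $\bD P$. The dual of any coherent sheaf satisfies (i). Applying this to $P$, we see that $\cM$ lies in degrees $\le0$.

Put $\cN=\bD(\cH^0\cM)$. Let $\tau$ be induced by $\kappa$, and let $\iota$ be induced by $\cM\to\cH^0\cM$. Then (i) and (ii) hold.

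For (iii), let $\cM'$ be the canonical truncation of $\cM$ in degrees $<0$. The exact sequence
\[
\cH^0(\Phi\cN)\longrightarrow P\xrightarrow{\ \gamma\ }\cH^0(T\cM')
\]
is compatible with the morphisms induced by $\kappa$. The last term is a successive extension of subquotients of the sheaves $\cH^j(T\cH^j\cM)$ with $j<0$. So it is nilpotent by Lemma~\ref{HP}. Hence $V^{e*}(\gamma)\circ\theta^e=0$ for large $e$. As $\theta$ is generically bijective, $\gamma$ is generically zero.
\end{proof}

\subsection{Local cohomology groups along fibers.}

\begin{lemma}\label{depth}
Let $\cK$ be $F^t_*\cZ$ or $F^t_*\cE^i$ for some $t\ge0$. Let $\cN$ satisfy Proposition~\ref{perverse}\,\textup{(i)}, and let $S$ be the finite support of $\cH^0\cN$. Then
\[
\Hom(\cN,\cK)=\Hom(\cH^0\cN,\cK)=\Hom_{\cO_A}(\cH^0\cN,\cH^0_S\cK).
\]
\end{lemma}
\begin{proof}
Let $S'\subset A$ be closed of dimension at most $l$. By semismallness, $a^{-1}(S')$ has codimension at least $i-l/2$ in $X$. Now $\cK$ is the pushforward of a complex of vector bundles on $X$ in degrees $\ge-i$. So its local cohomology along $S'$ lies in degrees $\ge-l/2$.

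For $l\ge1$, it follows that there is no nonzero morphism to $\cK$ from $\cH^{-l}(\cN)[l]$ or from $\cH^{-l}(\cN)[l+1]$. This gives the first equality. The case $l=0$ gives the second.
\end{proof}

Let $S\subset A$ be finite and put $Y=a^{-1}(S)$. On underlying groups,
\[
H^0_S(F^t_*\cE^i)=H^i_Y(X,\Omega^i_X),\qquad
H^0_S(F^t_*\cZ)=\ker\big(d\colon H^i_Y(X,\Omega_X^i)\to H^i_Y(X,\Omega_X^{i+1})\big).
\]
Here $\beta$ induces the inclusion of the second group in the first. We write $\Car$ for the map induced by $\alpha_i$.

\begin{lemma}\label{Cartier}
Let $W\subset H^i_Y(X,\Omega^i_X)$ be a finite $\F_p$-subspace of $d$-closed classes with $\Car(W)=W$. Then $\dim_{\F_p}W\le\nu$.
\end{lemma}
\begin{proof}
Let $\xi$ run over the generic points of the components of $Y$ of codimension $i$. The rest of $Y$ has larger codimension, so $H^i_Y(X,\Omega_X^i)$ injects into $\bigoplus_\xi H^i_\xi(\Omega_X^i)$.

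Over $\cO_{X,\xi}$, the complex $F_*\Omega_X^\bullet$ has free terms and free cohomology. Hence $\Car$ is given at $\xi$ by the Cartier operator. Write the completed local ring as $K[[t_1,\dots,t_i]]$. Then $H^i_\xi(\Omega_X^i)$ is the direct sum of the spaces
\[
t^{-m}\,\Omega_K^{\,i-\#I}\wedge\bigwedge_{s\in I}\dlog t_s .
\]
Here $I\subset\{1,\dots,i\}$, and $m\in\Z^i$ satisfies $m_s\ge0$ for $s\in I$ and $m_s\ge1$ for $s\notin I$. The differential preserves $m$. The Cartier operator sends a closed class of degree $m$ to degree $m/p$, and kills it unless $p\mid m$.

Every $w\in W$ satisfies $\Car^ew=w$ for some $e\ge1$. So its component at $\xi$ has degree $m=0$, which forces $I=\{1,\dots,i\}$. This component is therefore $c\cdot\dlog t_1\wedge\dots\wedge\dlog t_i$ with $c\in K$ and $c^{p^e}=c$. Thus $c$ lies in the algebraic closure of $\F_p$ in $K$. The degree of that field is the number of geometric components of $Y$ above $\xi$. The sum of these degrees is at most $\nu$.
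\end{proof}

\subsection{Comparison I: Chains and components of fibers}

\begin{theorem}\label{generic}
We have $\rho(\eta)\le\nu$.
\end{theorem}
\begin{proof}
Take $P,\theta,z,u$ from Lemma~\ref{P}, and $\cN,\tau,\iota$ from Proposition~\ref{perverse}. Compose $z$ and $u$ with $\iota$ and apply $\Phi^{-1}$. By Lemma~\ref{depth}, the resulting morphisms factor uniquely through the finite length sheaf $N=\cH^0\cN$. We obtain
\[
z'\colon N\to F^r_*\cZ,\qquad u'=\alpha_i\circ z'\colon N\to F^r_*\cE^i,\qquad \tau\colon N\to F_*N.
\]
By~\eqref{relation} and the uniqueness of the factorization, $\beta\circ z'=F_*(u')\circ\tau$.

Let $S=\supp N$, and let $W\subset H^i_{a^{-1}(S)}(X,\Omega^i_X)$ be the image of $\Gamma(N)$ under $u'$. For $s\in\Gamma(N)$, the class $z'(s)$ is closed, and
\[
z'(s)=u'(\tau s),\qquad \Car(z'(s))=u'(s).
\]
So $z'(\Gamma(N))$ is a subspace of the finite space $W$, and $\Car$ maps it onto $W$. Hence it equals $W$, and Lemma~\ref{Cartier} gives $\dim W\le\nu$.

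By Lemma~\ref{depth}, $u'$ factors through a quotient $N'$ of $N$ with $\Gamma(N')=W$. The transform $\Phi(N')$ is a vector bundle of rank $\dim W$, and $u\circ\iota$ factors through it. On the other hand, $\cH^0(u\circ\iota)$ has generic rank $\rk P=\rho(\eta)$. Therefore $\rho(\eta)\le\dim W\le\nu$.
\end{proof}

\begin{corollary}\label{divisor}
There is an effective divisor $Z\subset\Ah$, of degree $O(p^{2r+1})$ with respect to $\Theta$, such that $\rho(x)\le\nu$ for all $x\in(U\setminus Z)(\ol\F_p)$.
\end{corollary}
\begin{proof}
The equations defining a chain of length $2r$ form a morphism of vector bundles $\Psi\colon B_1\to B_2$ on $U$. Both bundles have rank bounded in terms of $r$. Both are filtered by subbundles with graded pieces $V^{t*}E^j$, where $t\le2r+1$. If $\mathrm{pr}$ is the projection to $z_r$, then
\[
\rho(x)=\rk(\Psi,\mathrm{pr})_x-\rk\Psi_x .
\]
Hence $\rho(x)\le\rho(\eta)\le\nu$ wherever $\Psi$ has its generic rank $e$. If $e=0$, we are done.

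Otherwise regard $\bigwedge^e\Psi$, by antisymmetrization, as a nonzero section of $(B_1^\vee\otimes B_2)^{\otimes e}$. It has a nonzero leading term in some graded piece of the induced filtration. That piece is a tensor product of $2e$ bundles $V^{t*}E^j$ or $V^{t*}(E^j)^\vee$. By the choice of $\Theta$, it embeds in a sum of copies of a line bundle numerically equivalent to $b\Theta$, with $b\le2ep^{2r+1}$.

Take a nonzero coordinate of the leading term. It extends to $\Ah$, because $\Ah\setminus U$ is finite. Its divisor $Z$ contains every point where $\bigwedge^e\Psi$ vanishes.
\end{proof}

\section{Arithmetic side}\label{sec:arith}

We return to varieties over $k$, and denote reduction at $v$ by a subscript. The prime $v\mid p$ is as in Section~\ref{reduction}. Let $T_\chi\subset H^d(X,\chi)(i)$ be the $\ol\Q_p$-space of Tate classes.

\subsection{Crystalline realization of Tate classes.}

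\begin{proposition}\label{crystal}
Let $n$ be prime to $p$, and assume that $\Sigma_v$ contains no point of order $n$. There is an isomorphism $\chi\mapsto x_\chi$ from the character group of $A[n]$ to $\Ah_v[n](\ol\F_p)$ such that, for every $\chi$ of order $n$, we have $x_\chi\in U$ and
\[
\dim T_\chi\le\rho(x_\chi).
\]
\end{proposition}
\begin{proof}
The isogeny $V$ permutes the points of order $n$, so they all lie in $U$.

The variety $X_n$ has a smooth projective model over $\Z_p$, \'etale over the model of $X$. Over $\ol\F_p$, we have the decomposition $[n]_*\cO_A=\bigoplus_xL_x$ into eigensheaves, where $x$ runs over $\Ah_v[n]$. Let $H$ be the summand of $H^d_{\dR}(X_n/\Z_p)$ on which $A[n]$ acts through characters of exact order $n$.

By the hypothesis on $\Sigma_v$, the corresponding Hodge cohomology modulo $p$ is concentrated in total degree $d$. Hence $H$ and the graded pieces of its Hodge filtration are free, and their formation commutes with reduction modulo $p$.

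The complex $F_*\Omega^\bullet$ and the isomorphism $\delta$ for $X_{n,v}$ are the pullbacks of those for $X_v$. By the projection formula,
\begin{equation}\label{eigen}
\Fil^iH\otimes\ol\F_p=\bigoplus_{x\text{ of order }n}B_x .
\end{equation}
The summand $B_x$ lies in the de Rham cohomology of $a^*F^*L_x=a^*L_{Vx}$. So it is an eigenspace for $A[n]$, and this defines the isomorphism $\chi\mapsto x_\chi$.

Let $\varphi$ be the crystalline Frobenius. The divided Frobenius $p^{-i}\varphi$ maps $\Fil^iH$ to $H$. Since $p>d+1$, its reduction modulo $p$ is the projection to $H^i(\Omega^i)$ followed by $\delta$; see~\cite{FM87}, and~\cite{HW} for this compatibility.

Let $T\subset H^d(X_{n,\ol k},\Q_p(i))$ be the space of Tate classes in the part of exact order $n$. It is stable under $A[n]$ and under $G_k$, which acts through a finite quotient. By the crystalline comparison theorem~\cite{FM87}, $T$ is crystalline at $v$, hence unramified. Moreover $D=D_{\mathrm{cris}}(T)$ is a subspace of $\Fil^iH[1/p]$ on which $p^{-i}\varphi$ acts with finite order. After an unramified extension of scalars, $D$ and $T$ are isomorphic as $A[n]$-modules.

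The lattice $\Lambda=D\cap H$ is saturated in $\Fil^iH$, and $p^{-i}\varphi$ is an automorphism of it. Under~\eqref{eigen}, we have
\[
\Lambda\otimes\ol\F_p=\bigoplus_x\Lambda_x,\qquad\Lambda_x\subset B_x,\qquad\dim\Lambda_{x_\chi}=\dim T_\chi .
\]
The map $\delta\circ\beta$ is an isomorphism from $\Lambda_x$ onto $\Lambda_{Vx}$ for every $x$. So $\alpha_j$ vanishes on all $\Lambda_x$ for $j\ne i$. Every $z_0\in\Lambda_x$ therefore starts the chain $z_{t+1}=\delta\beta(z_t)$, and $z_0\mapsto z_r$ is injective. Hence $\dim\Lambda_x\le\rho(x)$.
\end{proof}

\subsection{Torsion points on a divisor.}
The next lemma is an elementary variant of an inequality of Larsen--Pink~\cite{LP11}. The degree of a closed set is the sum of the degrees of its components.

\begin{lemma}\label{count}
Let $A'$ be a simple abelian variety of dimension $g$ over an algebraically closed field, with a projective embedding. Let $Z\subsetneq A'$ be closed of degree at most $D$, where $D\ge2$, and let $\Gamma\subset A'$ be a finite subgroup. Then
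\[
\#(Z\cap\Gamma)\le D^{c}\,(\#\Gamma)^{1-2^{-g}},
\]
where $c$ depends only on $g$.
\end{lemma}
\begin{proof}
We prove the bound $D^{c_e}(\#\Gamma)^{1-2^{-e}}$ by induction on $e=\dim Z<g$. The case $e=0$ is clear. At the cost of a factor $D$, we may take $Z$ irreducible.

The stabilizer of $Z$ is $\bigcap_{z\in Z}(Z-z)$. It is finite because $A'$ is simple. Each translate of $Z$ has degree at most $D$, and so is cut out by hypersurfaces of degree at most $D$. By B\'ezout's theorem, the stabilizer has at most $D^{e+1}$ points.

For $\gamma$ outside the stabilizer, $Z\cap(Z+\gamma)$ has dimension less than $e$ and degree at most $D^2$. Therefore
\[
\#(Z\cap\Gamma)^2=\sum_{\gamma\in\Gamma}\#\big(Z\cap(Z+\gamma)\cap\Gamma\big)
\le D^{e+1}\#\Gamma+D^{2c_{e-1}}(\#\Gamma)^{2-2^{1-e}} .
\]
Taking square roots completes the induction.
\end{proof}

\subsection{Comparison II: Tate classes and vertical classes}

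\begin{lemma}\label{vertical}
For every $\chi$, the vertical classes in $H^d(X,\chi)$ form a space of dimension $\nu$.
\end{lemma}
\begin{proof}
The morphism $X_n\to A$ is semismall. By the Hodge index theorem of de Cataldo--Migliorini~\cite{dCM02}, the intersection form on the $i$-dimensional components of each fiber is definite. Different fibers are disjoint, so the classes of all these components are linearly independent. The group $A[n]$ permutes them freely with $\nu$ orbits.
\end{proof}

\begin{theorem}\label{thm:tate}
There is a constant $c_0$ with the following property. Suppose that $A_v$ is absolutely simple, and that the order $n$ of $\chi$ is prime to $p$ and larger than $p^{c_0}$. Then $T_\chi$ is the space of vertical classes.
\end{theorem}
\begin{proof}
The points of $\Sigma_v$ have bounded degree over $\F_p$, so their orders are at most $p^{O(1)}$. Thus Proposition~\ref{crystal} applies if $c_0$ is large. By Lemma~\ref{vertical}, it suffices to rule out $\dim T_\chi>\nu$. Suppose that this inequality holds.

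By a theorem of Serre (see~\cite[Th\'eor\`eme~3]{Win02}), there is an integer $c_1\ge1$ such that the image of $G_k$ on the Tate module of $A$ contains the homotheties $b^{c_1}$ for all $b\in\widehat\Z^\times$. The group $G_k$ preserves Tate classes and permutes the eigenspaces. So the inequality also holds for every character $\chi^{b^{c_1}}$ with $b\in(\Z/n)^\times$.

By Proposition~\ref{crystal} and Corollary~\ref{divisor}, all the points $b^{c_1}x_\chi$ lie on $Z$. If $n$ has $\omega(n)$ prime factors, their number is at least
\[
\#(\Z/n)^\times/(2c_1^{\omega(n)})\gg_\varepsilon n^{1-\varepsilon}.
\]
Apply Lemma~\ref{count} to the cyclic group generated by $x_\chi$ in $\Ah_v$, which is absolutely simple. It gives
\[
n^{1-\varepsilon}\ll_\varepsilon p^{O(1)}\,n^{1-2^{-g}} .
\]
With $\varepsilon=2^{-g-1}$ we get $n\le p^{O(1)}$. This is a contradiction for large $c_0$.
\end{proof}

Together with Lemma~\ref{GV}, this proves Theorem~\ref{B}.

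\section{Proof of the stabilization theorem}\label{sec:proof}

\subsection{Choice of the prime}

\begin{lemma}\label{prime}
For every sufficiently large $n$, there is a prime $v\mid p$ to which Theorem~\ref{thm:tate} applies for all characters of order $n$.
\end{lemma}
\begin{proof}
Primes of degree one have density one. So by (H2), there are $\gg(\log n)^2/\log\log n$ primes $p\le(\log n)^2$ that lie below a prime $v$ as in Section~\ref{reduction} with $A_v$ absolutely simple. At most $\log_2n$ of them divide $n$. Any other one satisfies $p^{c_0}<n$ when $n$ is large.
\end{proof}

\begin{theorem}\label{thm:alg}
There is an $N\ge1$ such that $\Alg^j(X_n)$ is spanned by the pullback of $\Alg^j(X_{\gcd(n,N)})$ and the vertical classes of degree $2j$, for all $n$ and $j$. In particular, $\dim\Alg^i(X_n)-\nu n^{2g}$ is a periodic function of $n$.
\end{theorem}
\begin{proof}
Decompose $\Alg^j(X_n)\otimes\ol\Q$ under $A[n]$. Algebraic classes are Tate classes for every $p$. By Lemmas~\ref{GV} and~\ref{prime} and Theorem~\ref{thm:tate}, the $\chi$-part is therefore vertical as soon as the order of $\chi$ exceeds a constant $n_1$.

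Let $N$ be the least common multiple of $1,\dots,n_1$. The remaining characters factor through the group of the cover $X_m\to X$, where $m=\gcd(n,N)$. An algebraic class invariant under the group of $X_n\to X_m$ is a rational multiple of the pullback of its pushforward. This proves the first assertion. With Lemma~\ref{vertical}, it gives
\[
\dim\Alg^i(X_n)=\dim\Alg^i(X_m)+\nu(n^{2g}-m^{2g}).\qedhere
\]
\end{proof}

\section{Proofs of the Hodge, Tate and Mumford--Tate Conjectures for Prym varieties}\label{sec:prym}

Let $C$ and $J$ be as in Theorem~\ref{C}, and put $h=2g-2$. For $\chi\ne1$, the space $H_\chi$ has Hodge numbers $(g-1,g-1)$ by Riemann--Roch, and $H_{\chi^{-1}}=H_\chi^\vee(-1)$. Galois representations below are taken over a sufficiently large finite extension of $k$. By the \emph{monodromy group} we mean the identity component of the Zariski closure of the image.

\subsection{Large monodromy}

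\begin{lemma}\label{four}
The morphism $a\colon C^4\to J$ given by $x_1+x_2-x_3-x_4$ is semismall, with $\nu=2$.
\end{lemma}
\begin{proof}
Since $C$ is not hyperelliptic, its symmetric square embeds in $J_{\ol k}$ as a surface $W_2$. The fiber of $a$ over $t$ is finite over $W_2\cap(W_2+t)$.

A translation preserving $W_2$ preserves the theta divisor, so it is trivial. Hence the fibers over $t\ne0$ have dimension at most $1$. The fiber over $0$ consists of the two surfaces given by $\{x_1,x_2\}=\{x_3,x_4\}$.

Since $g\ge4$, four general points of the canonical curve are linearly independent, so $a$ is generically finite. Finally, the bounds on the fibers show that every divisor of $C^4$ has image of dimension at least $2$.
\end{proof}

\begin{theorem}\label{thm:big}
There is an $n_0$ such that, for every $\ell$ and every $\chi$ of order at least $n_0$, the $\ell$-adic monodromy group of $H_\chi$ contains $\SL_h$.
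\end{theorem}
\begin{proof}
By the K\"unneth formula,
\[
H^4(C^4,\chi)(2)=H_\chi^{\otimes2}\otimes(H_\chi^\vee)^{\otimes2}=\End(\End H_\chi).
\]
Choose $p$ by Lemma~\ref{prime}, and let $G$ be the $p$-adic monodromy group of $H_\chi$. It is reductive by Faltings~\cite{Fal83}.

By Theorem~\ref{thm:tate} and Lemma~\ref{four}, $\End_G(\End H_\chi)$ has dimension $2$. Hence $\mathfrak{sl}(H_\chi)$ is an irreducible representation of $G$. In particular, $G$ does not consist of scalars. The image of its Lie algebra in $\mathfrak{pgl}(H_\chi)=\mathfrak{sl}(H_\chi)$ is then a nonzero subrepresentation. So $G\supset\SL_h$.

The $\lambda$-adic realizations of $H_\chi$ form a semisimple compatible system over the field of values of $\chi$. By Hui~\cite[Theorem~3.19 and Remark~3.22]{Hui13}, the semisimple rank of the monodromy group in such a system is independent of $\lambda$. So it is always $h-1$. The only connected semisimple subgroup of $\SL_h$ of rank $h-1$ is $\SL_h$ itself.
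\end{proof}

\subsection{Hodge and Tate classes}
Embed $C_{\ol k}$ in its Jacobian, and let $C_n$ be its pullback under $[n]$.

\begin{lemma}[Schoen~\cite{Sch88}]\label{Schoen}
Let $\chi\ne1$ have order dividing $n$. The line $\bigwedge^hH_\chi\subset H^h(C_n^h)$ is spanned by a linear combination of algebraic classes.
\end{lemma}
\begin{proof}
Let $S$ be the $h$-th symmetric power of $C$, mapped to $J$ by $D\mapsto D-K_C$. The fiber over $0$ is $|K_C|=\mathbf P^{g-1}$. Its normal bundle is the kernel of a surjection $\cO^g\to\cO(1)$, so its self-intersection is $\pm1$.

The classes of its disjoint lifts to $S_n$ thus span the regular representation of $J[n]$. So $H^h(S,\chi)=\bigwedge^hH_\chi$ contains a nonzero algebraic class. Now pull back along $C_n^h\to S_n$.
\end{proof}

\begin{theorem}\label{thm:hodge}
Suppose that all $\chi\in\Xi$ have order at least $n_0$. Then the Hodge Conjecture, and for every $\ell$ the Tate and Mumford--Tate Conjectures, hold for all powers of $P_\Xi$.
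\end{theorem}
\begin{proof}
Extend scalars to $\ol\Q_\ell$. Let $G$ be the monodromy group of $H^1(P_\Xi)$, and let $\Hg$ be the Hodge group. Then $G\subset\mathbf G_m\cdot\Hg$ by Deligne~\cite{Del82}, and $G$ contains the homotheties $\mathbf G_m$ by Bogomolov~\cite{Bog80}.

Call $\chi,\chi'\in\Xi$ equivalent if $H_{\chi'}$ is isomorphic to $H_\chi$ or to $H_{\chi^{-1}}$ as a representation of $G$. Choose representatives $\chi_1,\dots,\chi_s$ of the classes. By Faltings~\cite{Fal83}, these isomorphisms come from endomorphisms of $P_\Xi$, so they commute with $\Hg$. By Lemma~\ref{Schoen}, $\Hg$ acts on each $H_\chi$ with determinant $1$. Hence
\[
G^{\mathrm{der}}\subset\Hg\subset\prod_{j=1}^s\SL(H_{\chi_j}).
\]

By Theorem~\ref{thm:big}, $G^{\mathrm{der}}$ surjects onto every factor. Suppose that it is not the whole product. Goursat's lemma for simple Lie algebras then gives indices $j\ne j'$ and a character $\psi$ of $G$ with
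\[
H_{\chi_{j'}}\cong H_{\chi_j^{\pm1}}\otimes\psi .
\]
The Galois character $\psi$ is Hodge--Tate. For every embedding, both spaces have the weights $0$ and $1$, each with multiplicity $g-1$. So all weights of $\psi$ are zero. Such a character has finite order on the inertia groups above $\ell$, and hence has finite order by class field theory. It is therefore trivial on the connected group $G$. This contradicts the choice of the $\chi_j$.

We conclude that $\Hg=\prod_j\SL(H_{\chi_j})$ and $G=\mathbf G_m\cdot\Hg$. This is the Mumford--Tate Conjecture.

By the first fundamental theorem of invariant theory for $\SL_h$, the invariants of $\Hg$ in the tensor algebra of $H^1(P_\Xi)$ are generated by tensors of degree $2$ and by the determinants $\bigwedge^hH_\chi$, under tensor products, permutations and endomorphisms of $P_\Xi$. The former are algebraic by the Lefschetz $(1,1)$ theorem. The latter are algebraic by Lemma~\ref{Schoen}.

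The cohomology of any power of $P_\Xi$ is generated by $H^1$, so the Hodge Conjecture holds for all powers. Since $G=\mathbf G_m\cdot\Hg$, the Tate classes are spanned by Hodge classes, and the Tate Conjecture follows.
\end{proof}

\end{document}
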